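\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2cm]{geometry}
\usepackage{hyperref}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\OOO}{\mathscr{O}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\uni}{\operatorname{u}}

\numberwithin{equation}{section}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\title{Conic bundles without unirational parametrizations of small degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every unirational parametrization of a standard conic bundle over $\PP^2$
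with very general discriminant curve of degree $d$ has degree at least $(d/102)^{1/6}$.
In particular, the degree of unirationality of rationally connected threefolds is unbounded.
\end{abstract}

\maketitle

We work over the field $\CC$. Varieties are projective unless stated otherwise.

\section{Introduction}
\label{section:intro}

For a threefold $X$, let $\uni(X)$ be the least degree of a dominant rational map
$\PP^3\dashrightarrow X$, and put $\uni(X)=\infty$ if there is no such map.
Suppose that $X\to\PP^2$ is a standard conic bundle whose discriminant is a smooth curve of degree $d\geqslant 3$.
Then $X$ is rationally connected.
The lines through a point of the discriminant turn $X$, birationally,
into a conic bundle surface over $\CC(t)$ with $K^2=9-d$.
As long as this number lies in the range of del Pezzo surfaces, $X$ is unirational:

\smallskip
\begin{center}\renewcommand{\arraystretch}{1.2}
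\begin{tabular}{|c|c|c|}
\hline
$d$&$\uni(X)$&reason\\
\hline\hline
$3$, $4$&$1$&$X$ is rational \cite{Prokhorov}\\
\hline
$5$&$1$ or $2$&$X$ is rational or birational to a cubic threefold \cite{Prokhorov}\\
\hline
$6$, $7$, $8$&finite&the theorem of Koll\'ar and Mella \cite{KollarMella}\\
\hline
\end{tabular}
\end{center}
\smallskip

\noindent
For large $d$, these threefolds are classical candidates for rationally connected varieties that are not unirational.
We show that $\uni(X)$ tends to infinity with $d$.

\begin{maintheorem}
Let $X\to\PP^2$ be a standard conic bundle whose discriminant is a very general plane curve of degree $d$.
If there is a dominant rational map $\PP^3\dashrightarrow X$ of degree $e$, then
$$
d\leqslant 102\,e^6.
$$
\end{maintheorem}

Every smooth plane curve of degree at least $3$ is the discriminant of a standard conic bundle \cite[\S3]{ArtinMumford}. This gives

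\begin{corollary}
\label{corollary:unbounded}
For every $e$, there is a smooth rationally connected threefold $X$ with $\uni(X)>e$.
\end{corollary}

By a criterion of Enriques, $X$ is unirational if and only if it contains a rational surface that dominates $\PP^2$.
If this surface has degree $e$ over $\PP^2$, then base change to it produces a parametrization of degree $e$.
So we also get

\begin{corollary}
\label{corollary:multisection}
In the setting of Main Theorem, every rational multisection of $X\to\PP^2$ has degree at least $(d/102)^{1/6}$.
\end{corollary}

The inequality $\uni(X)\geqslant 2$, that is, irrationality, goes back to Beauville and Sarkisov \cite{Beauville,Sarkisov1}.
The usual source of larger lower bounds is the torsion order, which divides the degree of every parametrization.
It is unbounded for Fano hypersurfaces of growing dimension \cite{CL,Schreieder}, but for a conic bundle over $\PP^2$ it divides $2$.
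We are not aware of an earlier statement like Corollary~\ref{corollary:unbounded} in any fixed dimension over $\CC$.
The closest result is due to Diller, Ji and Riedl \cite{DJR}, who proved the nonexistence of rational multisections of degree two.

\begin{remark}
\label{remark:torus}
A large discriminant is not enough, as one sees from surfaces with a torus action.
The classification of Du Val del Pezzo surfaces with infinite automorphism groups \cite{CheltsovProkhorov} contains the Iskovskikh surface.
Its twists by a non-split torus are birational to conic bundles $u^2-av^2=P(t)$ with $\deg P=4$.
Now take $a\in\CC[x]$ and $P\in\CC[t]$ of arbitrary degrees, and consider the threefold
$$
u^2-a(x)v^2=P(t).
$$
The substitution $t=a(x)s^2$ turns each linear factor of $P$ into a norm.
Hence this threefold has a parametrization of degree $2$, although its discriminant is a grid of arbitrarily many lines.
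\end{remark}

\begin{remark}
We do not prove that $X$ is not unirational: for a fixed $d$, our argument says nothing about parametrizations of large degree.
We have not tried to optimize the constants $102$ and $6$.
\end{remark}

The paper is organized as follows.
Section~\ref{section:preliminaries} collects the results that we quote, and two local lemmas.
In Sections~\ref{section:covers}, \ref{section:correspondences} and~\ref{section:preimage},
we prove a Lefschetz type theorem for covers of $\PP^2$ by rational surfaces (Theorem~\ref{theorem:lefschetz}).
Such covers of a given degree do not form a bounded family, so one cannot count parameters.
Instead, we show that their numerical invariants grow at most linearly in the degree of the branch curve,
and then apply the Hodge index theorem on the fibre square of the cover.
The Hodge index theorem on a fibre product of covers of the plane was used by Kulikov in his work on Chisini's conjecture \cite{Kulikov}.
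In Section~\ref{section:main}, we deduce Main Theorem.
There we combine a height inequality in the spirit of Mumford \cite{Mumford65}
with the surface swept out by the leaves of a foliation along a curve, as in \cite{BM}.

\subsection*{Notations.}
\begin{itemize}
\item
$\Delta\subset\PP^2$ is a very general curve of degree $d\geqslant 3$.
\item
On any variety with a given morphism to $\PP^2$, the letter $H$ denotes the pull-back of the class of a line.
\item
$C^\nu$ is the normalization of a curve $C$, and $D_{\red}$ is the reduced divisor with the same support as $D$.
\item
$(D\cdot D')_z$ is the local intersection number at $z$ of two divisors without common components.
\item
$\rho(S)$ is the Picard rank of a surface $S$.
\end{itemize}

\section{Conic bundles and normal surfaces}
\label{section:preliminaries}

A conic bundle $\pi\colon X\to S$ is \emph{standard} if $X$ is a smooth threefold, $S$ is a smooth surface,
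$\pi$ is flat, $-K_X$ is $\pi$-ample, and the relative Picard rank is $1$.
See \cite[\S3]{Prokhorov} for the basic theory.
Suppose that $S=\PP^2$ and that the discriminant is the smooth curve $\Delta$.
Then each fibre over $\Delta$ is a pair of distinct lines,
and these lines are parametrized by a \emph{connected} \'etale double cover $\widetilde{\Delta}\to\Delta$.
This cover is the residue along $\Delta$ of the Brauer class of the generic fibre.

\begin{theorem}[{\cite{Sarkisov1,Sarkisov2}}]
\label{theorem:sarkisov}
Let $S$ be a smooth rational surface.
\begin{enumerate}
\item
Every smooth conic over $\CC(S)$ is the generic fibre of a standard conic bundle $X'\to S'$,
where $S'$ has a birational morphism to $S$.
\item
If the discriminant $\Delta'$ of this conic bundle satisfies $|4K_{S'}+\Delta'|\neq\varnothing$, then $X'$ is not rational.
\end{enumerate}
\end{theorem}

Apart from smoothness, the next theorem is the only property of $\Delta$ that we use.

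\begin{theorem}[{\cite{Chen,PacienzaRousseau}}]
\label{theorem:chen}
Let $C$ be a smooth irreducible curve, and let $h\colon C\to\PP^2$ be a non-constant morphism with $h(C)\neq\Delta$. Then
$$
2g(C)-2+\#\,h^{-1}(\Delta)\geqslant(d-4)\deg h^*\OOO_{\PP^2}(1).
$$
\end{theorem}

This is usually stated for $h$ birational onto its image. The general case follows by the Riemann--Hurwitz formula.

On normal surfaces, we use Mumford's intersection pairing of Weil divisors \cite{Mumford61}.
It satisfies the Hodge index theorem and the projection formula for finite morphisms.
For effective divisors without common components, it is a sum of non-negative local terms.
If $\tau$ is a birational morphism of normal surfaces, then $(\tau_*D)^2\geqslant D^2$.

In the next two proofs, $x$ and $y$ are local coordinates at a point of $\Delta$ such that $\Delta=\{y=0\}$.

\begin{lemma}
\label{lemma:log}
Let $\psi\colon Z\to\PP^2$ be a surjective morphism with $Z$ smooth,
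and let $\Lambda$ be the divisorial part of the zero scheme of $\psi^*\Omega^2_{\PP^2}\to\Omega^2_Z$.
Let $F$ be a prime divisor with coefficient $n\geqslant 1$ in $\psi^*\Delta$.
Then the coefficient of $F$ in $\Lambda$ is at least $n-1$. If $\psi(F)$ is a point, it is at least $n$.
\end{lemma}

\begin{proof}
Let $u=0$ be an equation of $F$ at its general point. Then
$$
dx\wedge dy=y\,dx\wedge\Big(n\frac{du}{u}+\text{a regular form}\Big),
$$
and $y$ vanishes to order $n$. This gives the first assertion.
If $\psi(F)$ is a point, we may assume that $u$ divides $x$, and then $dx\wedge du/u$ is regular.
\end{proof}

\begin{lemma}
\label{lemma:local}
Let $Y\to\PP^2$ be a finite surjective morphism with $Y$ normal, and let $\Theta$ be the pull-back of $\Delta$.
Let $Q$ be the ramification divisor with all components lying over $\Delta$ deleted.
Then for every irreducible component $C$ of $\Theta$ and every point $z\in C$ one has
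$$
\big((\Theta_{\red}-C)\cdot C\big)_z\leqslant(Q\cdot C)_z.
$$
\end{lemma}

\begin{proof}
Near $z$, the pull-back $\eta$ of $dx\wedge dy/y$ has divisor $Q-\Theta_{\red}$.
Let $\mu\colon Y'\to Y$ be the minimal resolution, and let $C'$ be the proper transform of $C$.
Since $K_{Y'}$ is $\mu$-nef and $\mu^*C\geqslant C'$, we have
$$
\operatorname{div}_{Y'}(\eta)+C'=\mu^*Q-\mu^*(\Theta_{\red}-C)-M,
$$
where $M$ is effective and $\mu$-exceptional.
The residue of $\eta$ along $C'$ is a non-zero multiple of $dx$, so it is regular on $C^\nu$.
By adjunction, the pull-back of the left hand side to $C^\nu$ is the divisor of this residue plus the conductor of $C'$.
Thus it has non-negative degree over $z$. Since $M\cdot C'\geqslant 0$, the lemma follows.
\end{proof}

\section{Covers of the plane by rational surfaces}
\label{section:covers}

This section and the next two are devoted to the following result.

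\begin{theorem}
\label{theorem:lefschetz}
Let $\overline{S}$ be a normal rational surface, and let $\bar f\colon\overline{S}\to\PP^2$ be a finite morphism of degree $e$.
Suppose that $d>102e^6$. Then $\Gamma=\bar f^*\Delta$ is reduced and irreducible,
and $\Gamma^\nu\to\Delta$ does not factor through an \'etale cover of $\Delta$ of degree greater than $1$.
\end{theorem}

There is nothing to prove for $e=1$, so we assume that $e\geqslant 2$.
Let $S\to\overline{S}$ be the minimal resolution, and let $f\colon S\to\PP^2$ be the induced morphism.
Let $R\sim K_S+3H$ be the ramification divisor of $f$, including the contracted components, and put
$$
b=H\cdot R.
$$
Then $b>0$, because $\PP^2$ is simply connected.
The number $b$ is not bounded in terms of $e$. All our estimates will be linear in $b$, and in the end $b$ will cancel.

\begin{lemma}
\label{lemma:linear}
The divisor $R$ is nef, and $R^2+\rho(S)+2\leqslant 6b$.
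\end{lemma}

\begin{proof}
Suppose that $R\cdot C<0$ for an irreducible curve $C$.
Then $C^2<0$ and $K_S\cdot C<-3H\cdot C\leqslant 0$.
So $C$ is a $(-1)$-curve with $H\cdot C=0$, which contradicts the minimality of the resolution.
Next, $H^2=e$ and $K_S\cdot H=b-3e$, so that $R^2=K_S^2+6b-9e$.
Since $S$ is rational, we have $K_S^2=10-\rho(S)$. Hence $R^2+\rho(S)+2=6b+12-9e\leqslant 6b$.
\end{proof}

In particular, $0\leqslant R\cdot D\leqslant 6b$ whenever $0\leqslant D\leqslant R$.

Let $R'$ be the part of $R$ formed by the components that map onto curves other than $\Delta$,
and let $R''$ be the part formed by those that map onto $\Delta$.
We write $\overline{R}$ and $\overline{R}{}'$ for the push-forwards of $R$ and $R'$ to $\overline{S}$.

\begin{definition}
\label{definition:good}
Let $C$ be a component of $R'$ with coefficient $r$.
A \emph{contact point} is a point of $C^\nu$ that maps to $\Delta$.
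If the pull-back of $\Delta$ to $C^\nu$ has multiplicity $k$ at this point, its \emph{weight} is $rk$.
A contact point is \emph{good} if $k=1$ and its image in $S$ is a smooth point of $\Supp(R)$. Otherwise it is \emph{bad}.
Let $\Sigma\subset\Delta$ be the set of images of bad points.
\end{definition}

The total weight of the contact points over a point $P\in\Delta$ is $(f_*R'\cdot\Delta)_P$.

\begin{lemma}
\label{lemma:good}
\begin{enumerate}
\item
\label{good:form}
Near the image of a good point, there are analytic coordinates in which $f(u,v)=(u^{r+1},v)$,
the curve $C$ is given by $u=0$, and $f^*\Delta$ is given by $v=0$.
\item
\label{good:unibranch}
The curve $\bar f^{-1}(\Delta)$ has a single analytic branch at every point over $\Delta\setminus\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $y=0$ be an equation of $\Delta$, let $u=0$ be an equation of $C$, and put $v=f^*y$.
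Since $k=1$, the functions $u$ and $v$ are coordinates, and $f$ maps the germ of $C$ isomorphically onto a germ $\{x=0\}$ transversal to $\Delta$.
Write $f^*x=u^{l}w$, where $u$ does not divide $w$.
The Jacobian of $f$ is $u^{l-1}(lw+u\,\partial w/\partial u)$, and it vanishes only on $C$.
Thus $l=r+1$ and $w$ is a unit. This gives \eqref{good:form}.

Take a point of $\overline{S}$ over $\Delta\setminus\Sigma$.
If it lies on $\overline{R}{}'$, then it is the image of a good point, and \eqref{good:form} applies.
Otherwise $\bar f$ is unramified outside $\Delta$ near this point, so it has the form $(u,v)\mapsto(u,v^l)$.
This gives~\eqref{good:unibranch}.
\end{proof}

\begin{lemma}
\label{lemma:bad}
The total weight of the bad points is at most $13eb$. Moreover,
$$
\lambda:=\sum_{P\in\Sigma}(f_*R'\cdot\Delta)_P\leqslant 13e^2b.
$$
\end{lemma}

\begin{proof}
Let $C$ be a component of $R'$ with coefficient $r\leqslant e-1$.
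Let $g$ be the genus of $C^\nu$, and let $s$ be the number of points of $C^\nu$ that lie over singular points of $\Supp(R)$.
By Theorem~\ref{theorem:chen}, the sum of the numbers $k-1$ over the contact points of $C^\nu$ is at most $2g-2+4H\cdot C$.
Since $k\leqslant 2(k-1)$ for $k\geqslant 2$, the sum of the numbers $k$ over the bad points of $C^\nu$ is at most
\begin{equation}
\label{equation:bad}
s+2(2g-2+4H\cdot C)\leqslant 2(2g-2+s)+8H\cdot C.
\end{equation}
Adjunction gives $2g-2+s\leqslant(K_S+R_{\red})\cdot C$.
It also gives $-C^2\leqslant K_S\cdot C+2\leqslant R\cdot C$, so that
$$
R_{\red}\cdot C\leqslant C^2+(R-rC)\cdot C\leqslant rR\cdot C.
$$
Therefore \eqref{equation:bad} is at most $2eR\cdot C+2H\cdot C$.
Multiplying by $r$ and summing over $C$, we bound the total weight of the bad points by $2eR^2+2b\leqslant 13eb$.

In particular, $\#\Sigma\leqslant 13eb$.
At a good point of weight $r$, the local degree of $f$ is $r+1$.
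So the good points over any one point of $\Delta$ have total weight at most $e-1$.
Hence $\lambda\leqslant 13eb+13e(e-1)b$.
\end{proof}

\begin{corollary}
\label{corollary:Gamma}
The divisor $\bar f^*\Delta$ has an irreducible component $\Gamma$ with coefficient $1$ such that
$$
\overline{R}\cdot\Gamma\geqslant\frac{db}{3e}.
$$
\end{corollary}

\begin{proof}
We claim that $H\cdot R'\geqslant b/2$. This is clear if $R''=0$.
Otherwise, let $C$ be a component of~$R''$.
We have $C^2\leqslant R\cdot C$: this is obvious if $C^2\leqslant 0$, and in the other case $C$ is nef.
Since $C$ dominates~$\Delta$, we get
$$
d(d-3)\leqslant(K_S+C)\cdot C\leqslant 2R\cdot C\leqslant 12b.
$$
Then $H\cdot R''\leqslant(e-1)d\leqslant 12(e-1)b/(d-3)\leqslant b/2$, which proves the claim.

So the good points have total weight at least $db/2-13eb\geqslant db/3$.
By Lemma~\ref{lemma:good}, each of them lies on a unique component of $\bar f^*\Delta$, this component has coefficient $1$,
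and its local intersection number with $\overline{R}$ is the weight of the point.
There are at most $e$ such components, and none of them is a component of $\overline{R}$. The assertion follows.
\end{proof}

\section{Self-correspondences of the cover}
\label{section:correspondences}

Let $T\subset S\times S$ be an irreducible component of $S\times_{\PP^2}S$ that dominates $\PP^2$ and is not the diagonal.
Both projections $T\to S$ have the same degree $m=m_T$, and $\sum_Tm_T=e-1$.
Choose a resolution $\widetilde{T}\to T$ on which the scheme-theoretic preimage of the diagonal is a Cartier divisor $E=E_T$, possibly zero.
Let $p,q\colon\widetilde{T}\to S$ be the projections, so that $f\circ p=f\circ q$.

\begin{lemma}
\label{lemma:E}
\begin{enumerate}
\item
\label{E:sum}
The components of $E$ that map onto curves in $\PP^2$ have coefficient $1$,
and $\sum_Tp_*E_T=R$ modulo curves contracted by $f$.
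\item
\label{E:bound}
One has $E\leqslant p^*R$.
\end{enumerate}
\end{lemma}

\begin{proof}
At a general point of a curve that is not contracted by $f$, we have $f(u,v)=(u^{l},v)$ for some $l\geqslant 1$.
The non-diagonal branches of the fibre square are given by $u'=\zeta u$ and $v'=v$, where $\zeta^l=1$ and $\zeta\neq 1$.
There are $l-1$ of them, and on each the diagonal cuts out the curve $u=0$. This proves \eqref{E:sum}.

Let $F=\{t=0\}$ be a component of $E$ with coefficient $n$.
Near a general point of $F$, and in local coordinates on $S$, we have $q=p+t^nw$, where the vector $w$ does not vanish on $F$.
Expanding the equality $f\circ q=f\circ p$, we get $(df\circ p)\,w\equiv 0\bmod t^n$.
Hence $t^n$ divides $\det(df)\circ p$, which proves~\eqref{E:bound}.
\end{proof}

\begin{lemma}
\label{lemma:trace}
One has $E^2\geqslant-6mb$.
\end{lemma}

\begin{proof}
Let $L$ be the intersection number of $T$ and the diagonal in $S\times S$.
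The excess intersection formula \cite[Theorem~6.3]{Fulton} gives
$$
L=-K_S\cdot p_*E-E^2.
$$
On the other hand, $L$ is the Lefschetz number of the operator $p_*q^*$ on the cohomology of $S$.
There is no odd cohomology, and the operator is multiplication by $m$ on $H^0$, on $H^4$ and on the class $H$.
The orthogonal complements of $H$ in the real N\'eron--Severi spaces of $S$ and $\widetilde{T}$ are negative definite.
On the first of them, both $p^*$ and $q^*$ multiply lengths by $\sqrt{m}$, and $p_*$ is adjoint to $p^*$.
So the norm of $p_*q^*$ on this complement is at most $m$. Since $H^2(S,\RR)$ is spanned by divisors, we obtain
$$
L\leqslant m\big(\rho(S)+2\big).
$$
As $R$ is nef, Lemma~\ref{lemma:E}\eqref{E:bound} gives
\begin{equation}
\label{equation:ER}
K_S\cdot p_*E\leqslant p^*R\cdot E\leqslant mR^2.
\end{equation}
Thus $-E^2\leqslant m(R^2+\rho(S)+2)\leqslant 6mb$ by Lemma~\ref{lemma:linear}.
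\end{proof}

By Lemma~\ref{lemma:E}\eqref{E:sum}, we have $\sum_TH\cdot E_T=b$.
Therefore we can choose $T$ such that the number $c=H\cdot E/(mb)$ satisfies
\begin{equation}
\label{equation:c}
\frac{1}{e-1}\leqslant c\leqslant\frac{1}{m}.
\end{equation}
We fix such a $T$. Let $\overline{T}$ be the normalization of $\PP^2$ in $\CC(T)$,
let $\bar p,\bar q\colon\overline{T}\to\overline{S}$ be the induced finite morphisms,
and let $\overline{E}$ be the push-forward of $E$ to $\overline{T}$.

\begin{corollary}
\label{corollary:A}
The divisor $A=\overline{E}-c\,\bar p^*\overline{R}$ satisfies $A\cdot H=0$ and $A^2\geqslant-18mb$.
\end{corollary}

\begin{proof}
The equality is the definition of $c$.
Since $A$ is the push-forward of $E-cp^*R$, we have
$$
A^2\geqslant(E-cp^*R)^2\geqslant-6mb-2cmR^2\geqslant-6mb-12b
$$
by Lemma~\ref{lemma:trace}, \eqref{equation:ER} and \eqref{equation:c}.
\end{proof}

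\section{The preimage of a very general curve}
\label{section:preimage}

Let $\Gamma$ be the curve from Corollary~\ref{corollary:Gamma},
and let $\Gamma^\nu\xrightarrow{\ \varphi\ }\Delta^{\sharp}\to\Delta$ be the factorization through the maximal \'etale subcover.
Let $\Theta$ be the pull-back of $\Delta$ to $\overline{T}$.
Call a component $C$ of $\Theta$ \emph{separating} if $\bar p(C)=\Gamma$ and one of the following holds:
\begin{itemize}
\item $\bar q(C)\neq\Gamma$;
\item $\bar q(C)=\Gamma$, and the morphisms $\varphi\circ\bar p$ and $\varphi\circ\bar q$ from $C^\nu$ to $\Delta^{\sharp}$ are different.
\end{itemize}
Write $\Theta=\Theta_1+\Theta_2$, where $\Theta_2$ consists of the separating components, taken with their coefficients in $\Theta$.
These coefficients are at most $m$, because $\bar p$ has degree $m$ and $\Gamma$ has coefficient $1$ in $\bar f^*\Delta$.

\begin{lemma}
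\label{lemma:disjoint}
Over $\Delta\setminus\Sigma$, the divisor $\Theta_2$ meets neither $\Theta_1$ nor $\overline{E}$.
\end{lemma}

\begin{proof}
Let $z\in\Theta_2$ be a point over $\Delta\setminus\Sigma$, and put $z_1=\bar p(z)$ and $z_2=\bar q(z)$.
By Lemma~\ref{lemma:good}\eqref{good:unibranch}, the curve $\bar f^{-1}(\Delta)$ has one branch at $z_1$ and one branch at $z_2$.
Every branch of $\Theta$ at $z$ is mapped to the first by $\bar p$ and to the second by $\bar q$. The first branch belongs to $\Gamma$.

If $z_2\notin\Gamma$, then all components through $z$ are separating.
If $z_2\in\Gamma$, then we may regard $z_1$ and $z_2$ as points of $\Gamma^\nu$.
Two $\Delta$-morphisms from a connected curve to the \'etale cover $\Delta^{\sharp}$ either coincide or differ at every point.
So a component through $z$ is separating if and only if $\varphi(z_1)\neq\varphi(z_2)$, and again all of them are.
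Thus $z\notin\Theta_1$. In both cases $z_1\neq z_2$, so that $z\notin\overline{E}$.
\end{proof}

\begin{lemma}
\label{lemma:small}
Both $\Theta_1\cdot\Theta_2$ and $\overline{E}\cdot\Theta_2$ are at most $26e^4b$.
\end{lemma}

\begin{proof}
Let $Q$ be the divisor from Lemma~\ref{lemma:local} for the cover $\overline{T}\to\PP^2$. We claim that
$$
Q\leqslant\bar p^*\overline{R}{}'+\bar q^*\overline{R}{}'.
$$
Indeed, suppose that the two images in $\overline{S}$ of a prime divisor have ramification indices $l_1$ and $l_2$ over $\PP^2$.
By Abhyankar's lemma, its own index is $l=\operatorname{lcm}(l_1,l_2)$.
The claim says that $l-1\leqslant 2l-l/l_1-l/l_2$,
and this holds because $l/l_1+l/l_2\leqslant l^2/(l_1l_2)+1\leqslant l+1$.

In the following sums, $z$ runs through the points of $\overline{T}$ over $\Sigma$.
We use Lemma~\ref{lemma:disjoint}, then Lemma~\ref{lemma:local} for each component of $\Theta_1$, and then the projection formula:
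$$
\Theta_1\cdot\Theta_2\leqslant m\sum_z\big(\Theta_1\cdot(\Theta_2)_{\red}\big)_z\leqslant m\sum_z(\Theta\cdot Q)_z\leqslant 2m^2\lambda.
$$

Write $\overline{E}=\overline{E}{}'+\overline{E}{}''$, where $\overline{E}{}''$ is the part lying over $\Delta$.
By Lemma~\ref{lemma:E}\eqref{E:sum}, the divisor $\overline{E}{}''$ is reduced,
and $\bar p$ maps its components to components of $\overline{R}$, which differ from $\Gamma$.
Hence $\overline{E}{}''\leqslant\Theta_1$.
The same lemma gives $\bar p_*\overline{E}{}'\leqslant\overline{R}{}'$, so that
$$
\overline{E}{}'\cdot\Theta_2\leqslant\sum_z(\overline{E}{}'\cdot\Theta)_z\leqslant\lambda.
$$
Thus both numbers are at most $(2m^2+1)\lambda\leqslant 2e^2\lambda$. It remains to apply Lemma~\ref{lemma:bad}.
\end{proof}

\begin{proposition}
\label{proposition:separating}
There are no separating components.
\end{proposition}

\begin{proof}
Suppose that $\Theta_2\neq 0$. Then $\bar p_*\Theta_2$ is a positive integral multiple of $\Gamma$.
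By Corollary~\ref{corollary:Gamma}, Lemma~\ref{lemma:small} and \eqref{equation:c}, we have
\begin{equation}
\label{equation:lower}
-A\cdot\Theta_2=c\,\overline{R}\cdot\bar p_*\Theta_2-\overline{E}\cdot\Theta_2\geqslant\frac{db}{3e^2}-26e^4b.
\end{equation}
Choose $\delta\in(0,1]$ such that $V=\Theta_2-\delta\Theta$ is orthogonal to $H$.
Since $\Theta\sim dH$, we have $A\cdot V=A\cdot\Theta_2$ and
$$
V^2=V\cdot\Theta_2=(1-\delta)\,\Theta\cdot\Theta_2-\Theta_1\cdot\Theta_2\geqslant-26e^4b.
$$
Now the Hodge index theorem and Corollary~\ref{corollary:A} give
$$
(A\cdot\Theta_2)^2\leqslant A^2\,V^2\leqslant 468e^5b^2\leqslant(8e^4b)^2,
$$
where we used $e\geqslant 2$.
Comparing this with \eqref{equation:lower}, we get $d\leqslant 3e^2(26e^4+8e^4)=102e^6$, contrary to our assumption.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:lefschetz}]
Let $G$ be the absolute Galois group of $\CC(\PP^2)$, and let $\Omega$ be the transitive $G$-set with $e$ elements that corresponds to $\CC(S)$.
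Let $G_\Delta\subset G$ be a decomposition group of $\Delta$,
and let $J$ be the kernel of the surjection from $G_\Delta$ to the \'etale fundamental group of $\Delta$.
The components of $\bar f^{-1}(\Delta)$ correspond to the $G_\Delta$-orbits in $\Omega$.
Let $\Omega_0$ be the orbit that corresponds to $\Gamma$. Then $\Delta^{\sharp}$ corresponds to the set $\Omega_0/J$.
Since $\Gamma$ has coefficient $1$, it is enough to prove that $J$ acts transitively on $\Omega$.
We do this by induction on $e$.

The surface $T$ corresponds to a $G$-orbit in $\Omega\times\Omega$ outside the diagonal, which we view as a directed graph on $\Omega$.
The components of $\Theta$ correspond to the $G_\Delta$-orbits of its edges.
Proposition~\ref{proposition:separating} says that $j\in J\cdot i$ for every edge $(i,j)$ with $i\in\Omega_0$.
The graph is finite and vertex-transitive, so any two vertices of a connected component are joined by a directed path.
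Therefore, for $i\in\Omega_0$, the orbit $J\cdot i$ contains the connected component of $i$.

The connected components form a transitive $G$-set with fewer than $e$ elements.
It corresponds to a field between $\CC(\PP^2)$ and $\CC(S)$, which is rational by Castelnuovo's theorem.
By induction, $J$ permutes the connected components transitively. Hence $J\cdot i=\Omega$.
\end{proof}

\section{The proof of Main Theorem}
\label{section:main}

Let $\pi\colon X\to\PP^2$ be a standard conic bundle with discriminant $\Delta$.
Main Theorem is a consequence of the following more precise result.

\begin{theorem}
\label{theorem:covers}
Let $Z$ be a rationally connected threefold, and let $h\colon Z\dashrightarrow X$ be a dominant rational map of degree $e$.
Suppose that $d>102e^6$.
Then $Z$ is birational to $X\times_{\PP^2}\overline{S}$ for a rational surface $\overline{S}$ that is finite over $\PP^2$,
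and $Z$ is not rational.
\end{theorem}

We may assume that $Z$ is smooth and that $h$ is a morphism. Put $\psi=\pi\circ h$, and let
$$
Z\xrightarrow{\ \bar\psi\ }\overline{S}\xrightarrow{\ \bar f\ }\PP^2
$$
be its Stein factorization.
The surface $\overline{S}$ is rationally connected, hence rational.
A general fibre of $\bar\psi$ is a smooth irreducible curve of some genus $\gamma$, and it covers a fibre of $\pi$ with some degree $n\leqslant e$.
By Theorem~\ref{theorem:lefschetz}, the curve $\Gamma=\bar f^*\Delta$ is reduced and irreducible, and the curve
$$
\widetilde{\Gamma}=\Gamma^\nu\times_\Delta\widetilde{\Delta}
$$
is connected. We will show that $\gamma=0$.

Suppose for the moment that $\gamma\geqslant 1$.
Let $N\to\overline{S}$ be a morphism from a smooth curve whose image contains a general point.
Let $W$ be a resolution of the component of $N\times_{\overline{S}}Z$ that dominates $N$,
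and let $W\to W_0$ be the contraction to the relatively minimal model over $N$.
Denote by $\omega$ the pull-back of $K_{W_0/N}$ to $W$.
It is nef, by Arakelov's theorem \cite{Arakelov} if $\gamma\geqslant 2$, and by Kodaira's canonical bundle formula if $\gamma=1$.

Let $a\in N$ be a point at which $N$ meets $\Gamma$ transversally, at a point where $\bar f$ is \'etale.
Then $N\times_{\PP^2}X$ is smooth near the fibre over $a$, and this fibre consists of two $(-1)$-curves $\ell_1$ and $\ell_2$.
Let $V_a$ be the pull-back of $\ell_1-\ell_2$ to $W$. Then
$$
V_a^2=-4n.
$$

\begin{lemma}
\label{lemma:symmetry}
There is a dense open subset $\Gamma^\circ\subset\Gamma$, independent of $N$,
such that the following holds whenever $a$ maps to $\Gamma^\circ$:
one has $\omega\cdot V_a=0$, and the fibre of $W_0$ over $a$ is singular.
\end{lemma}

\begin{proof}
Over the local ring of $\overline{S}$ at the generic point of $\Gamma$,
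take the minimal regular model of the generic fibre of $\bar\psi$,
and take a regular model that maps both to it and to the pull-back of $X$.
Spread them out to smooth threefolds $Z_0$ and $Z_1$, projective and flat over an open subset $S^\circ\subset\overline{S}$ that meets $\Gamma$.
Put $\Gamma^\circ=\Gamma\cap S^\circ$.
After shrinking $S^\circ$, the map $\bar f$ is \'etale on $S^\circ$, and $K_{Z_0/S^\circ}$ is nef on all fibres.
Stratify the preimages of $\Gamma^\circ$ and apply generic smoothness to the strata.
Shrinking again, we may assume that at each point of $Z_i$ over $\Gamma^\circ$
the image of the differential of $Z_i\to S^\circ$ contains the tangent line of $\Gamma^\circ$.
Then both $Z_i$ pull back to surfaces that are smooth near the fibre over $a$. The pull-back of $Z_0$ is $W_0$ there.

Analytically near a point of $\Gamma^\circ$, the preimage of $\Gamma^\circ$ in $S^\circ\times_{\PP^2}X$
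is a sum $L_1+L_2$ of two Cartier divisors, one for each sheet of $\widetilde{\Gamma}$.
Let $L_i'$ be the pull-back of $L_i$ to $Z_1$.
The degree of the pull-back of $K_{Z_0/S^\circ}$ on the fibres of $L_i'\to\Gamma^\circ$ is locally constant.
So it defines a locally constant function on an open subset of the connected curve $\widetilde{\Gamma}$, namely the preimage of $\Gamma^\circ$.
Hence it is the same for $i=1$ and $i=2$. This means that $\omega\cdot V_a=0$.

Suppose that the fibre of $W_0$ over $a$ is smooth.
Then the preimage of $\Gamma^\circ$ in $Z_0$ is a reduced divisor whose general fibre over $\Gamma^\circ$ is irreducible.
The coefficients of its proper transform in $L_1'$ and $L_2'$ are integers with sum $1$.
They are equal, again because $\widetilde{\Gamma}$ is connected. This is absurd.
\end{proof}

\begin{proposition}
\label{proposition:genus}
One has $\gamma=0$.
\end{proposition}

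\begin{proof}
Suppose that $\gamma\geqslant 1$.
Let $\mathscr{F}$ be the kernel of $T_Z\to\psi^*T_{\PP^2}$.
It is a line bundle, and it is a subbundle of $T_Z$ outside a closed subset of codimension at least $2$.
With $\Lambda$ as in Lemma~\ref{lemma:log}, the isomorphism $\Omega_Z^2\cong T_Z\otimes\OOO_Z(K_Z)$ gives
$$
c_1(\mathscr{F})=-K_Z-3H+\Lambda.
$$
Let $\Phi$ be the sum of those components of $\psi^*\Delta$ that have coefficient $1$ and dominate $\Delta$.
Then Lemma~\ref{lemma:log} gives
\begin{equation}
\label{equation:Phi}
\psi^*\Delta\leqslant\Phi+2\Lambda.
\end{equation}

Take $N=\PP^1$, and let $\sigma\colon N\to Z$ be a general deformation of a very free rational curve.
If $Z$ is a blow up of $\PP^3$, a general line will do.
Such a curve avoids any given subset of codimension $2$ and meets any given reduced divisor transversally (see \cite[II.3]{Kollar}).
So $\mathscr{F}$ is a subbundle along $\sigma(N)$,
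and Lemma~\ref{lemma:symmetry} applies to each of the $\Phi\cdot N$ points $a$ with $\sigma(a)\in\Phi$.
Put
$$
t=H\cdot N>0,\qquad\kappa=-\deg\sigma^*\mathscr{F}=K_Z\cdot N+3t-\Lambda\cdot N.
$$

Let $W$ be the minimal resolution of the normalization of the dominating component of $N\times_{\overline{S}}Z$.
The graph of $\sigma$ gives a section $P\subset W$, and we claim that $P^2=-\kappa$.
Indeed, near any point of $\sigma(N)$, choose analytic coordinates $z_1,z_2,z_3$ in which $\mathscr{F}$ is generated by $\partial/\partial z_3$.
The equations $z_1=z_1(\sigma(s))$ and $z_2=z_2(\sigma(s))$ define a smooth germ of a surface in $N\times Z$.
This germ is the branch of the dominating component that contains the graph.
Hence it is isomorphic to a germ of $W$ along $P$, and the normal bundle of $P$ is $\sigma^*\mathscr{F}$.

Let $P_0$ be the image of $P$ in $W_0$. Adjunction gives
$$
0\leqslant\omega\cdot P=-P_0^2\leqslant-P^2=\kappa.
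$$
Since $K_Z\cdot N<0$ and $\Lambda\cdot N\geqslant 0$, we get $\kappa<3t$ and $\Lambda\cdot N<3t$.
Then \eqref{equation:Phi} gives
$$
\Phi\cdot N>(d-6)t.
$$

Suppose that $\gamma=1$.
By Lemma~\ref{lemma:symmetry}, the elliptic surface $W_0$ has at least $\Phi\cdot N$ singular fibres.
As it has a section, its topological Euler number equals $12\,\omega\cdot P$.
So $(d-6)t<36t$, which is false.

Suppose that $\gamma\geqslant 2$. The divisor $D=P-\omega/(2\gamma-2)$ has degree zero on the fibres of $W\to N$, and
$$
D^2\geqslant-\kappa-\frac{\kappa}{\gamma-1}\geqslant-2\kappa>-6t.
$$
For each of our points $a$, we have $P\cdot V_a=\pm1$, so that $D\cdot V_a=\pm1$ by Lemma~\ref{lemma:symmetry}.
The divisors $V_a$ lie in distinct fibres. By the Hodge index theorem,
$$
0\geqslant\Big(D+\sum_a\frac{D\cdot V_a}{4n}V_a\Big)^2=D^2+\frac{\Phi\cdot N}{4n}>-6t+\frac{(d-6)t}{4n}.
$$
So $d<24e+6$, which is also false.
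\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:covers}]
Let $C_Z$ and $C_X$ be the generic fibres of $Z$ and $X\times_{\PP^2}\overline{S}$ over $\overline{S}$.
By Proposition~\ref{proposition:genus}, both are conics.
The Brauer class of $C_X$ has residue $\widetilde{\Gamma}$ along $\Gamma$, so it is non-zero.
It vanishes over the function field of $C_Z$, because $C_Z$ maps to $C_X$.
By the theorems of Amitsur and Witt \cite[Theorems~5.4.1 and~1.4.2]{GS}, the two conics are isomorphic.
This proves the first assertion.

Let $X'\to S'$ be a standard model of this conic as in Theorem~\ref{theorem:sarkisov},
with $S'$ mapping birationally onto $\overline{S}$.
Its discriminant $\Delta'$ contains the proper transform $\Gamma'$ of $\Gamma$, since the Brauer class ramifies along $\Gamma$.
Let $f'\colon S'\to\PP^2$ be the induced morphism, and let $\Lambda'$ be its ramification divisor.
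All components of $f'^*\Delta-\Gamma'$ are contracted by $f'$, so that $\Lambda'\geqslant f'^*\Delta-\Gamma'$ by Lemma~\ref{lemma:log}.
Therefore
$$
4K_{S'}+\Delta'\sim(d-12)H+\big(4\Lambda'-f'^*\Delta+\Gamma'\big)+(\Delta'-\Gamma')
$$
is linearly equivalent to an effective divisor.
By Theorem~\ref{theorem:sarkisov}, the threefold $X'$ is not rational, and neither is $Z$.
\end{proof}

Taking $Z=\PP^3$, we obtain Main Theorem.

\end{document}
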